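\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Perm}{\mathrm{Perm}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\rec}{\mathrm{rec}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cO}{\mathcal{O}}
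\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cok}{cok}

\title[The $p$-adic Stark conjecture without Leopoldt's conjecture]{On the $p$-adic Stark conjecture at $s=1$\\ without Leopoldt's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We determine the leading term at $s=1$ of the $p$-adic zeta function of every totally real number field, whether or not Leopoldt's conjecture holds. The formula involves a comparison period that never vanishes and that equals the usual period whenever the latter is non-zero. With this period, the $p$-adic Stark conjecture at $s=1$ holds unconditionally for all virtual permutation characters, and for all characters of totally real extensions of $\Q$ with affine Galois group. Johnston and Nickel proved these cases under Leopoldt's conjecture. For an arbitrary rational-valued character we prove the formula up to a $(p-1)$-st root of unity, and we show that this is trivial for further classes of characters. We also obtain, for each odd $p$, a non-abelian family in which the conjecture holds in its original form.
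\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and a finite Galois extension $E/F$ of totally real number fields, with group $G$. A character $\rho$ of $G$ has a complex Artin $L$-function and, by work of Deligne and Ribet \cite{DR}, Cassou-Nogu\`es \cite{CN} and Greenberg \cite{Gr}, a $p$-adic one. The $p$-adic Stark conjecture at $s=1$ goes back to Serre and Tate \cite[Chapitre VI, \S 5]{Ta}. In the form used by Burns and Venjakob \cite{BV} and by Johnston and Nickel \cite[Conjecture 4.9]{JN}, it predicts the equality of leading terms
\begin{equation}\label{eq:stark}
L_{p,\Sigma}^{*}(1,\rho)=\Omega_{j}(\rho)\cdot j\bigl(L_{\Sigma}^{*}(1,\rho^{j^{-1}})\bigr)
\end{equation}
for every isomorphism $j:\C\cong\C_{p}$. Here $\Omega_{j}(\rho)$ is the $\rho$-part of the quotient of the $p$-adic regulator of $E$ by its real regulator.

Johnston and Nickel proved \eqref{eq:stark} for absolutely abelian characters \cite[Theorem 6.2]{JN}. Their non-abelian results rest on Colmez's residue formula \cite{Co} and assume Leopoldt's conjecture for $E$ at $p$. Under that assumption they obtained \eqref{eq:stark} for virtual permutation characters and for affine groups \cite[Proposition 5.3, Theorem 10.5]{JN}. For rational-valued $\rho$ they obtained its $n_{\rho}$-th power, where $n_{\rho}$ is the least positive integer for which $n_{\rho}\rho$ is a virtual permutation character.

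Leopoldt's conjecture is needed there for two reasons. First, \eqref{eq:stark} cannot hold if $\Omega_{j}(\rho)=0$. Second, even if $\Omega_{j}(\rho)\neq0$, Artin induction expresses $L_{p,\Sigma}(s,\rho)$ in terms of $p$-adic zeta functions of subfields of $E$. Their residues might vanish, and Colmez's formula then gives only $0/0$. The main conjectures of Wiles \cite{Wi} and of \cite{JN2} do not help by themselves, because they determine leading terms only up to $p$-adic units.

In this article we remove both obstacles. In \S\ref{sec:period} we define a period $\Omega_{j}^{*}(\rho)\in\C_{p}^{\times}$ from the units of $E$ and the cyclotomic Iwasawa module. It equals $\Omega_{j}(\rho)$ whenever $\Omega_{j}(\rho)\neq 0$. We then study the equality
\begin{equation}\label{eq:starkstar}
L_{p,\Sigma}^{*}(1,\rho)=\Omega_{j}^{*}(\rho)\cdot j\bigl(L_{\Sigma}^{*}(1,\rho^{j^{-1}})\bigr).
\end{equation}
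Our main result, Theorem \ref{thm:main}, is that for every rational-valued $\rho$ this holds up to a root of unity whose order divides $\gcd(n_{\rho},p-1)$. If $\rho$ is the trace of a character with values in the subfield of $\Q(\zeta_{p})$ of degree $e$, then $p-1$ may be replaced by $(p-1)/e$. We assume nothing about Leopoldt defects, $\mu$-invariants or the semisimplicity of Iwasawa modules.

Here are three consequences.
\begin{enumerate}
\item Equality \eqref{eq:starkstar} holds for all characters of $G$ if $G$ is a symmetric group, or if $F=\Q$ and $G\cong\F_{q}\rtimes\F_{q}^{\times}$. For each such character $\rho$, the original conjecture \eqref{eq:stark} is thus equivalent to the non-vanishing of the single period $\Omega_{j}(\rho)$.
\item Equality \eqref{eq:starkstar} holds for characters that are not virtual permutation characters, where it was not known even under Leopoldt's conjecture. Examples are Serre's character of $Q_{8}\times C_{3}$ at $p=3$, and all rational-valued characters when $|G|$ is prime to $p-1$.
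\item Let $2^{a}$ exactly divide $p-1$, and let $E/\Q$ be any totally real extension with group $C_{p}\rtimes C_{2^{a+1}}$, where a generator acts by inversion. Let $E'$ be the subfield of index two. Then \eqref{eq:stark} itself holds unconditionally for the character with $L$-function $\zeta_{E}/\zeta_{E'}$.
\end{enumerate}

The best possible statement for rational-valued characters would be \eqref{eq:starkstar} for all of them and for all primes. We do not reach it. For instance, a sign remains undetermined for the two-dimensional character of $Q_{8}$, and we do not treat $p=2$.

The main work is the case of the trivial character (Theorem \ref{thm:cnf}). Let $\delta$ be the Leopoldt defect of $F$. We twist the $p$-adic zeta function by a tamely ramified character and compute its $\delta$-th derivative in the tame direction in two ways. The analytic computation uses a cochain version of Colmez's argument, with denominators independent of the tame level, together with the cocycles of Spie{\ss} and of Dasgupta and Spie{\ss} \cite{Sp,DS}. The algebraic computation uses the abelian equivariant main conjecture, which was deduced in \cite{JN2} from the work of Dasgupta and Kakde \cite{DK}. The auxiliary primes are chosen in the manner of Kolyvagin and of Taylor and Wiles. Both answers contain a product of Euler factors that vanishes at $s=1$ to the available precision. We cancel it by working to a much higher order in the cyclotomic variable. What remains on each side is a non-degenerate regulator.

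\subsection*{Notation and conventions}
The prime $p$ is odd throughout. The set $\Sigma$ is a finite set of places of the base field containing the set $S$ of places above $p\infty$. Leading terms are taken with respect to $s-1$. We write $\N$ for absolute norms, $\log$ for the $p$-adic logarithm, $k(\fq)$ for the residue field of a prime $\fq$, and $\kappa$ for the projection of the cyclotomic character to $1+p\Z_{p}$. Reciprocity maps $\rec_{\fq}$ send uniformisers to arithmetic Frobenius elements. Matrices act on row vectors.

\section{Algebraic preliminaries}

\subsection{Characters of finite groups}
Let $\Perm(G)$ be the group of virtual characters generated by the $\ind_{H}^{G}\one_{H}$. By Artin's induction theorem, $n_{\rho}$ divides $|G|$ for every rational-valued virtual character $\rho$. If $\rho$ is the character of a representation $W$ over $\C_{p}$ and $M$ is a $\Q_{p}[G]$-module, put $M^{\rho}=\mathrm{Hom}_{G}(W,\C_{p}\otimes M)$. For a $G$-endomorphism $\phi$ of $\C_{p}\otimes M$ we write $\det(\phi)^{\rho}$ for its determinant on $M^{\rho}$. We use the same notation over $\C$.

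\subsection{Perturbed determinants}

\begin{lemma}\label{lem:perturb}
Let $A$ be a square matrix over a field, with kernel of dimension $\delta$.
\begin{enumerate}
\item If $B$ has $\delta$ columns, $C$ has $\delta$ rows and $W$ is any $\delta\times\delta$ matrix, then
\[
\det\begin{pmatrix}A&B\\-C&W\end{pmatrix}=\det(A+BC).
\]
\item If $A'$ has rank at most $\delta$ and induces $f:\ker A\to\cok A$, then $\det(A+A')=c\det(f)$. Here $c\neq0$ depends only on $A$ and on the bases used to compute $\det(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $A=\mathrm{diag}(1,\dots,1,0,\dots,0)$. Let $B_{0}$ consist of the last $\delta$ rows of $B$, and $C_{0}$ of the last $\delta$ columns of $C$. Expansion along the zero rows and columns of $A$ shows that the block determinant is $\det(B_{0}C_{0})$. It is therefore independent of $W$, and taking $W=1$ gives (1). Writing $A'=BC$ gives (2).
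\end{proof}

We denote the determinant in (2) by $\det(A+f)$, and use the same notation for linear maps between spaces of equal dimension.

\begin{lemma}\label{lem:presentation}
Let $V$ be a $\Q_{p}[[T]]$-module of finite dimension $d$, and let $T_{V}$ be the action of $T$. Let $A(T)$ be a square matrix presenting $V$, with $\det A(T)=cT^{d}+\cdots$. Identify $\cok A(0)$ with $\cok T_{V}$, and identify $\ker A(0)$ with $\ker T_{V}$ by $a\mapsto aA(T)/T$. Then for every $f:\ker T_{V}\to\cok T_{V}$ we have
\[
\det(A(0)+f)=c\cdot\det(-T_{V}+f).
\]
\end{lemma}

\begin{proof}
The quotient $\det(A(0)+f)/c$ is unchanged if we add an identity block to $A(T)$ or change the bases of the two free modules. Over a local ring, any two square presentations of $V$ are related by these operations. So we may use the presentation $T-T_{V}$ on $V[[T]]$, for which the claim is clear.
\end{proof}

\section{The comparison periods}\label{sec:period}

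\subsection{The usual period}
Let $E^{0}$ be the kernel of $\Tr_{E/\Q}$. The real and $p$-adic logarithms give $G$-homomorphisms
\[
\mu_{\infty}:\R\otimes\cO_{E}^{\times}\xrightarrow{\ \sim\ }\R\otimes E^{0},\qquad
\mu_{p}:\Q_{p}\otimes\cO_{E}^{\times}\longrightarrow\Q_{p}\otimes E^{0}.
\]
We extend scalars to $\C_{p}$, using $j$ in the case of $\mu_{\infty}$. Then $\Omega_{j}(\rho)=\det(\mu_{p}\mu_{\infty}^{-1})^{\rho}$ by \cite[Lemma 4.20]{JN}. Leopoldt's conjecture says that $\ker\mu_{p}=0$.

\subsection{The Iwasawa module}\label{subsec:iwasawa}
Let $E_{\infty}$ be the cyclotomic $\Z_{p}$-extension of $E$, and let $\gamma$ generate $\Gamma=\Gal(E_{\infty}/E)$. Let $X$ be the Galois group of the maximal abelian pro-$p$-extension of $E_{\infty}$ unramified outside $p$. It is a finitely generated torsion $\Z_{p}[[\Gamma]]$-module. Let $V$ be the largest subspace of $\Q_{p}\otimes X$ on which $\gamma$ is unipotent. It is a direct summand, and it carries the nilpotent operator
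\[
\nabla=\log(\gamma)/\log\kappa(\gamma).
\]
The group $\Gamma$ is central in $\Gal(E_{\infty}/F)$. Letting $g\in\Gal(E_{\infty}/F)$ act as $g\exp(-\log\kappa(g)\nabla)$ therefore defines an action of $G$ on $V$ that commutes with $\nabla$.

Class field theory gives a $G$-isomorphism
\[
\rec:\cok\mu_{p}\xrightarrow{\ \sim\ }\Q_{p}\otimes X_{\Gamma}=\cok\nabla,
\]
which sends $\log x$ to $\rec_{p}(x)$ for semilocal units $x$ of norm one.

We need an equally explicit isomorphism between the kernels. Let $\tilde X$ be the Galois group of the maximal abelian pro-$p$-extension of $E_{\infty}$. By \cite[(11.3.5)]{NSW} there is an exact sequence
\[
0\longrightarrow\textstyle\prod_{w\nmid p}I_{w}\longrightarrow\tilde X\longrightarrow X\longrightarrow0,
\]
where $w$ runs over the finite primes of $E$ and $I_{w}$ is induced from the inertia group at $w$. The map $\rec_{w}$ identifies $\Z_{p}\otimes k(w)^{\times}$ with $(I_{w})_{\Gamma}$. Tate's theorem $H^{2}(E,\Q_{p}/\Z_{p})=0$ \cite[\S6]{Se2} implies that $\tilde X^{\Gamma}=0$. The snake lemma thus identifies $X^{\Gamma}$ with the kernel of the reciprocity map on $\prod_{w\nmid p}\Z_{p}\otimes k(w)^{\times}$. By class field theory, this kernel is the isomorphic image of the group of elements of $\Z_{p}\otimes\cO_{E}^{\times}$ that are locally trivial above $p$.

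Hence for $x\in X^{\Gamma}$ with lift $\tilde x\in\tilde X$ there is a unique such element $\theta_{\gamma}(x)$ with
\begin{equation}\label{eq:theta}
(\gamma-1)\tilde x=\bigl(\rec_{w}\theta_{\gamma}(x)\bigr)_{w}\quad\text{in }\textstyle\prod_{w\nmid p}(I_{w})_{\Gamma}.
\end{equation}
We obtain a $G$-isomorphism, independent of $\gamma$,
\[
\theta=\theta_{\gamma}/\log\kappa(\gamma):\ker\nabla\xrightarrow{\ \sim\ }\ker\mu_{p}.
\]
For a linear map $f:\ker\mu_{p}\to\cok\mu_{p}$ we put $f'=\rec\circ f\circ\theta$.

\subsection{The modified period}
The source and target of $\mu_{p}$ are isomorphic $\Q_{p}[G]$-modules, and hence so are its kernel and cokernel.

\begin{definition}
Choose a $G$-isomorphism $f:\ker\mu_{p}\to\cok\mu_{p}$ and put
\[
\Omega_{j}^{*}(\rho)=\frac{\det((\mu_{p}+f)\mu_{\infty}^{-1})^{\rho}}{\det(\nabla+f')^{\rho}}\in\C_{p}^{\times}.
\]
\end{definition}

By Lemma \ref{lem:perturb}, the numerator and denominator are non-zero multiples of the determinant of $f$ on $\rho$-parts. So $\Omega_{j}^{*}(\rho)$ does not depend on $f$. It is multiplicative in $\rho$ and thus extends to virtual characters. If $\nabla=0$ we may choose $f'$ to be the identity. The result is then a regulator corrected by a Bockstein homomorphism, in the spirit of \cite{BV}.

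\begin{lemma}\label{lem:omega}\leavevmode
\begin{enumerate}
\item Let $\rho$ be a character. Then $\Omega_{j}(\rho)\neq0$ if and only if $V^{\rho}=0$, and in this case $\Omega_{j}^{*}(\rho)=\Omega_{j}(\rho)$.
\item For $H\leq G$, the space $V^{H}$ is isomorphic to the space $V$ of the field $E^{H}$, and $\Omega_{j}^{*}(\ind_{H}^{G}\one_{H})$ is the period $\Omega_{j}^{*}(\one)$ of the trivial extension $E^{H}/E^{H}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $\nabla$ is nilpotent on $V^{\rho}$ with kernel $(\ker\mu_{p})^{\rho}$.

For (2), note that $\gamma$ does not have the eigenvalue $1$ on any $I_{w}$. So $V$ is unchanged if we allow ramification above the primes ramified in $E/F$. The Hochschild--Serre sequence then shows that the natural map of Galois groups identifies $V^{H}$ with the space $V$ of $E^{H}$. The norm and the trace do the same for the source and target of $\mu_{p}$. These maps commute with $\mu_{p}$, $\mu_{\infty}$, $\nabla$ and $\rec$. They also commute with $\theta$, by the norm compatibility of $\rec_{w}$ and because replacing $\gamma$ by $\gamma^{i}$ multiplies both the left side of \eqref{eq:theta} and $\log\kappa(\gamma)$ by $i$.
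\end{proof}

\begin{remark}\label{rmk:sigma}
Enlarging $\Sigma$ multiplies both leading terms in \eqref{eq:starkstar} by the same non-zero Euler factors. The quotient of the two sides is therefore independent of $\Sigma$.
\end{remark}

\section{Shintani cones at $s=1$}\label{sec:shintani}

Let $F$ be totally real of degree $n\geq2$, with ring of integers $\cO$. Put $\cO_{p}=\Z_{p}\otimes\cO$ and $D=1+p\cO_{p}$. Let $F_{+}$ be the group of totally positive elements of $F$ that lie in $D$. Determinants of $n$ vectors are taken with respect to a fixed $\Z$-basis $1,\omega_{2},\dots,\omega_{n}$ of $\cO$.

We compute the homology of a subgroup $\Delta\leq F_{+}$ with the complex of tuples of elements of any group between $\Delta$ and $F_{+}$. The class $\gamma_{1}\wedge\dots\wedge\gamma_{i}\in\bigwedge^{i}\Delta=H_{i}(\Delta,\Z)$ is represented by
\begin{equation}\label{eq:wedge}
\sum_{\sigma\in S_{i}}\sgn(\sigma)\,(1,\gamma_{\sigma(1)},\gamma_{\sigma(1)}\gamma_{\sigma(2)},\dots,\gamma_{\sigma(1)}\cdots\gamma_{\sigma(i)}).
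\end{equation}

\subsection{Cones and test functions}
For a ring $R$, let $\cS(R)$ be the module of locally constant compactly supported $R$-valued functions on the finite ad\`eles of $F$ away from $p$. The group $F_{+}$ acts by $(\eta\phi)(x)=\phi(\eta^{-1}x)$. We regard $\phi$ as a function on $F\cap D$. If $R$ is a $\Z_{p}$-algebra, let $I(\phi)\in R$ be the Haar integral of $\phi$, where the integral ad\`eles have volume $1$. Then $I(\eta\phi)=\N\eta^{-1}I(\phi)$.

Let $w=(0,\dots,0,1)\in\R^{n}=\R\otimes F$, which lies in no rational hyperplane. For $v=(v_{1},\dots,v_{n})\in F_{+}^{n}$ put $c_{v}(x)=\sgn\det(v)$ if $x+tw\in\sum\R_{>0}v_{i}$ for all small $t>0$, and $c_{v}(x)=0$ otherwise. Extend $c$ linearly to chains. We have $c_{\eta v}(\eta x)=c_{v}(x)$. We use two known facts (see \cite[\S1]{CDG} and \cite{DF}).
\begin{itemize}
\item[(C1)] The function $c$ vanishes on boundaries $\partial(v_{0},\dots,v_{n})$.
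\item[(C2)] Let $u_{1},\dots,u_{n-1}\in F_{+}$ be units with $\det(1,\mu_{\infty}u_{1},\dots,\mu_{\infty}u_{n-1})>0$, generating a group $U$. Let $\vartheta$ be the chain \eqref{eq:wedge} for $u_{1}\wedge\dots\wedge u_{n-1}$. Then $\sum_{u\in U}c_{\vartheta}(ux)=1$ for all totally positive $x$.
\end{itemize}

For $1/p\leq r<1$, let $\cA_{r}$ be the Banach algebra of power series over $\Q_{p}$ in the coordinates of $x-1$ that converge on the closed polydisc of radius $r$. Put $\cA=\cA_{1/p}$. Write $\partial_{y}$ for the derivative in the direction $y$.

Let $\phi\in\cS(\Z)$. Choose a positive integer $M$, exactly divisible by $p$, such that each $Mv_{i}$ is a period of $\phi$. Let $\Pi$ be the half-open parallelepiped spanned by the $Mv_{i}$ whose translates tile the support of $c_{v}$. For a linear form $\xi$ that is negative on the $v_{i}$ we have
\begin{equation}\label{eq:gen}
\sum_{x\in F\cap D}c_{v}(x)\phi(x)e^{\xi(x)}=\frac{\sum_{x\in\Pi\cap F\cap D}c_{v}(x)\phi(x)e^{\xi(x)}}{\prod_{i}(1-e^{M\xi(v_{i})})}.
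\end{equation}
The product of \eqref{eq:gen} with $\prod_{i}\xi(v_{i})$ is the Laplace transform of the functional
\[
\cB_{v,\phi}(g)=(-M)^{-n}\sum_{x\in\Pi\cap F\cap D}c_{v}(x)\phi(x)\Bigl(\prod_{i=1}^{n}\sum_{l\geq0}B_{l}\frac{(M\partial_{v_{i}})^{l}}{l!}\,g\Bigr)(x)
\]
on polynomials $g$, where the $B_{l}$ are the Bernoulli numbers. In particular, $\cB_{v,\phi}$ is independent of $M$. We have $pB_{l}\in\Z_{p}$, and the operators $(M\partial_{v_{i}})^{l}/l!$ have norm at most $1$ on $\cA$. So $\cB_{v,\phi}$ extends to $\cA$ with norm at most $p^{2n}$, whatever $v$ and $\phi$ are. We extend the definition linearly to $\phi\in\cS(\Z_{p})$.

Let $v^{(i)}$ be the $i$-th face of $(v_{0},\dots,v_{n})$. Counting points in $\Pi$ and using (C1), respectively, we get
\begin{equation}\label{eq:B}
\cB_{v,\phi}(1)=(-p)^{-n}I(\phi)\det(v),\qquad
\sum_{i=0}^{n}(-1)^{i}\cB_{v^{(i)},\phi}(\partial_{v_{i}}g)=0\quad(g\in\cA).
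\end{equation}

\subsection{Primitives of the inverse norm}
Let $\mathsf{E}$ be the Euler operator, so that $g$ is homogeneous of degree $a$ when $\mathsf{E}g=ag$. We have $\mathsf{E}\partial_{y}=\partial_{y}(\mathsf{E}-1)$.

\begin{lemma}\label{lem:primitive}
For each $v\in D^{n}$ there is a unique $H_{v}\in\cA$ such that
\[
\partial_{v_{1}}\cdots\partial_{v_{n}}H_{v}=\N^{-1},\qquad \mathsf{E}H_{v}\text{ is constant},\qquad H_{v}(v_{1})=0.
\]
The map $v\mapsto H_{v}$ is continuous, and hence bounded. For each $v_{0}\in D$ there is $H\in\cA$ such that $\partial_{v_{0}}H=H_{v}$ and $(\mathsf{E}-1)H$ is linear.
\end{lemma}

\begin{proof}
Let $y\in D$ and write $x=zy+x'$ with $x'$ in the span of $\omega_{2},\dots,\omega_{n}$. Passing to the coordinates $(z-1,x')$ preserves the norm of each $\cA_{r}$, and $\partial_{y}=\partial/\partial z$. A function $g\in\cA_{r}$ that is homogeneous of degree $a\in\Z$ is determined by its restriction to $z=1$. So it has the form
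\[
g=\sum_{m\geq0}z^{a-m}g_{m}(x'),\qquad\|g\|_{r}=\max_{m}\|g_{m}\|_{r},
\]
where $g_{m}$ is a homogeneous polynomial of degree $m$. We integrate termwise in $z$. If $a\leq-2$, this gives the unique primitive that is homogeneous of degree $a+1$. If $a=-1$, it gives the sum of $g_{0}\log z$ and a homogeneous function of degree $0$. Up to constants, this is the only primitive whose image under $\mathsf{E}$ is constant.

Since $|1/l|_{p}\leq l$ for $l\geq1$, this integration is bounded from $\cA_{r}$ to $\cA_{r'}$ for $r'<r$. It depends on $y$ only through a change of coordinates, which is strongly continuous in $y$. The function $\N^{-1}$ is homogeneous of degree $-n$ and lies in every $\cA_{r}$. Integrating $n$ times proves existence, uniqueness and continuity.

Finally, take $y=v_{0}$ and write $H_{v}=c\log z+\sum z^{-m}g_{m}$. The termwise primitive $H$ satisfies $(\mathsf{E}-1)H=cz+g_{1}$.
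\end{proof}

\subsection{A bounded cochain}
Put
\[
\Phi(v,\phi)=\cB_{v,\phi}(H_{v}),\qquad
b(v_{0},\dots,v_{n})=(-p)^{-n}\det(v^{(0)})\,H_{v^{(0)}}(v_{0}).
\]
There is an integer $a_{0}$, depending only on $F$ and $p$, such that $p^{a_{0}}\Phi$ and $p^{a_{0}}b$ take values in $\Z_{p}$. By uniqueness, $H_{\eta v}(\eta x)=\N\eta^{-1}H_{v}(x)$ for $\eta\in F_{+}$. Hence $b$ is $F_{+}$-invariant and
\begin{equation}\label{eq:equiv}
\Phi(\eta v,\eta\phi)=\N\eta^{-1}\Phi(v,\phi).
\end{equation}

\begin{prop}\label{prop:coboundary}
We have $\Phi(\partial(v_{0},\dots,v_{n}),\phi)=I(\phi)\,b(v_{0},\dots,v_{n})$. Moreover, $b$ is a cocycle, and it induces on $H_{n}(F_{+},\Z)$ the homomorphism
\[
\Reg(\gamma_{1}\wedge\dots\wedge\gamma_{n})=p^{-n}\det(\log\gamma_{1},\dots,\log\gamma_{n})\in\Z_{p}.
\]
\end{prop}

\begin{proof}
Take $H$ as in Lemma \ref{lem:primitive}, with $v=v^{(0)}$. By uniqueness, $\partial_{v_{i}}H$ differs from $H_{v^{(i)}}$ by a constant. Since $\sum(-1)^{i}\det(v^{(i)})v_{i}=0$, the two formulas \eqref{eq:B} give
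\[
\sum_{i=0}^{n}(-1)^{i}\cB_{v^{(i)},\phi}\bigl(\partial_{v_{i}}H-(\partial_{v_{i}}H)(v_{0})\bigr)=0.
\]
The argument of $\cB$ is $H_{v^{(i)}}$ for $i\geq1$, and is $H_{v^{(0)}}-H_{v^{(0)}}(v_{0})$ for $i=0$. This proves the first claim, which implies that $b$ is a cocycle.

Replacing each $\gamma_{i}$ by $\gamma_{i}^{p^{l}}$ multiplies $b(\gamma_{1}\wedge\dots\wedge\gamma_{n})$ by $p^{ln}$. Put $Y_{i}=\log\gamma_{i}$, and let $L$ be the differential of $H_{(1,\dots,1)}$ at $1$. By the continuity of $H_{v}$,
\[
\lim_{l\to\infty}p^{-ln}\,b\bigl(1,\gamma_{1}^{p^{l}},\dots,(\gamma_{1}\cdots\gamma_{n})^{p^{l}}\bigr)=(-1)^{n-1}p^{-n}L(Y_{1})\det(1,Y_{2},\dots,Y_{n}).
\]
By Cramer's rule, the alternating sum of these limits over $S_{n}$ is
\[
(-1)^{n-1}p^{-n}(n-1)!\,L(1)\det(Y_{1},\dots,Y_{n}).
\]
On scalars $z$ we have $H_{(1,\dots,1)}(z)=L(1)\log z$, and the $n$-th derivative of this is $z^{-n}$. So $L(1)=(-1)^{n-1}/(n-1)!$, and the claim follows.
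\end{proof}

\subsection{Smoothing}\label{subsec:smoothing}
Let $\alpha\in F_{+}$ generate a prime ideal $\fc$ of prime norm $\ell$. Let $F_{+}'$ be the group of elements of $F_{+}$ that are units above $\ell$. Let $\cS'(R)\subset\cS(R)$ consist of the products of the characteristic function of $\Z_{\ell}\otimes\cO$ with an $\alpha$-invariant function on the ad\`eles away from $p\ell$. For $\phi\in\cS'(R)$ put
\[
\phi^{\fc}=\phi-\ell\cdot\alpha\phi=(1-\ell\,1_{\fc})\phi=-\sum_{\psi\neq1}\psi\phi,
\]
where $\psi$ runs over the additive characters of $\cO/\fc$.

If all $v_{i}$ lie in $F_{+}'$, we may take $M$ prime to $\ell$. The series \eqref{eq:gen} for $\psi\phi$ then has denominator $\prod(1-\psi(Mv_{i})e^{M\xi(v_{i})})$, and each $1-\psi(Mv_{i})$ is a $p$-adic unit. So the series for $\phi^{\fc}$ is the Laplace transform of a $\Z_{p}$-valued measure $\nu_{v,\phi}$ on $D$. This is the measure of Cassou-Nogu\`es \cite{CN}. We use her interpolation theorem in the following form (see also \cite{CDG}).
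\begin{itemize}
\item[(C3)] For $\phi\in\cS'(\Z)$ and an integer $i\geq0$, the analytic continuation of the series $\sum_{x\in F\cap D}c_{v}(x)\phi^{\fc}(x)\N x^{-s}$ takes the value $\int_{D}\N^{i}d\nu_{v,\phi}$ at $s=-i$.
\end{itemize}
By (C1), $\nu$ vanishes on boundaries. It is equivariant for $F_{+}'$. Put $\Psi_{0}(v,\phi)=\int_{D}\N^{-1}d\nu_{v,\phi}$.

\begin{prop}\label{prop:residue}
Let $\Delta\leq F_{+}'$ be finitely generated, with $\N\eta\equiv1\bmod p^{k}$ for all $\eta\in\Delta$. Let $Z\in H_{n-1}(\Delta,\cS'(\Z/p^{k}))$, with image $I(Z)\in\bigwedge^{n-1}\Delta\otimes\Z/p^{k}$. If $k\geq a_{0}$, then
\[
\Psi_{0}(Z)\equiv\Reg(\alpha\wedge I(Z))\bmod p^{k-a_{0}}.
\]
\end{prop}

\begin{proof}
Comparing Laplace transforms gives $\cB_{v,\phi^{\fc}}(g)=\int_{D}\partial_{v_{1}}\cdots\partial_{v_{n}}g\,d\nu_{v,\phi}$. Together with \eqref{eq:equiv}, this shows that
\[
\Psi_{0}(v,\phi)=\Phi(v,\phi^{\fc})=\Phi(v,\phi)-\Phi(\alpha^{-1}v,\phi).
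\]
The prism operator
\[
h(v_{1},\dots,v_{i})=\sum_{l=1}^{i}(-1)^{l-1}(v_{1},\dots,v_{l},\alpha^{-1}v_{l},\dots,\alpha^{-1}v_{i})
\]
commutes with $\Delta$ and satisfies $\partial h+h\partial=\alpha^{-1}-1$. On homology with trivial coefficients it induces the exterior product with $\alpha^{-1}$. Both $I$ and $p^{a_{0}}\Phi$ are $\Delta$-invariant modulo $p^{k}$. So for a cycle $z$ representing $Z$, Proposition \ref{prop:coboundary} gives
\[
p^{a_{0}}\Psi_{0}(z)=-(p^{a_{0}}\Phi)(\partial hz)=-(p^{a_{0}}b)(hI(z))=p^{a_{0}}\Reg(\alpha\wedge I(Z))
\]
in $\Z/p^{k}$.
\end{proof}

\section{The $p$-adic class number formula}

\subsection{Statement}
We apply \S\ref{sec:period} with $E=F$. Write $\zeta_{F,p}$ for the $p$-adic zeta function of $F$, and $\zeta_{F,S}$ for its Dedekind zeta function without the Euler factors above $p$.

\begin{theorem}\label{thm:cnf}
Let $F$ be a totally real number field and let $p$ be an odd prime. Then $\zeta_{F,p}$ has order $\dim V-1$ at $s=1$, and
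\[
\zeta_{F,p}^{*}(1)=\Omega_{j}^{*}(\one)\cdot j(\zeta_{F,S}^{*}(1)).
\]
\end{theorem}

The statement about the order is a known consequence of \cite{Wi}. Put $\delta=\dim\ker\mu_{p}$. If $\delta=0$, the theorem is Colmez's formula; see \cite[Proposition 5.1]{JN}. For the rest of this section we assume that $\delta\geq1$.

Identify $\Z_{p}[[\Gamma]]$ with $\Lambda=\Z_{p}[[T]]$ by $\gamma=1+T$, and put $\varrho=\log\kappa(\gamma)$. For $x\in D$, or for an ideal $x$ prime to $p$, put $[x]=(1+T)^{\log(\N x)/\varrho}$. For an ideal this is its Artin symbol in $\Gamma$.

We fix the following data:
\begin{itemize}
\item a basis $e_{1},\dots,e_{\delta}$ of the kernel of $\mu_{p}$ on $\Z_{p}\otimes\cO^{\times}$, which is a direct summand;
\item elements $y_{1},\dots,y_{\delta}\in p\cO_{p}$ of trace zero that give a basis of $\cok\mu_{p}$;
\item a basis $u_{1},\dots,u_{n-1}$ of $U=\cO^{\times}\cap F_{+}$ oriented as in (C2), with its chain $\vartheta$.
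\end{itemize}
Let $h_{+}$ be the order of the ray class group of $F$ modulo $p\infty$. The analytic class number formula reads
\begin{equation}\label{eq:acnf}
\zeta_{F,S}^{*}(1)=\frac{h_{+}}{np^{n}}\det(1,\mu_{\infty}u_{1},\dots,\mu_{\infty}u_{n-1}).
\end{equation}

\subsection{Auxiliary primes}\label{subsec:aux}
Let $k$ be a large integer and put $k'=k+\delta$. The symbol $O(p^{k})$ denotes a quantity of $p$-adic size at most a constant times $p^{-k}$. The constant is independent of $k$ and of the five choices below. The order of these choices matters.

\smallskip
(a) Let $\mathrm{Sel}$ be the finite group of classes in $F^{\times}/F^{\times p^{k'}}$ all of whose valuations vanish modulo $p^{k'}$. Choose a finite set $Q_{0}$ of primes with $\N\fq\equiv1\bmod p^{k'}$ such that $\mathrm{Sel}$ injects into $\prod_{\fq\in Q_{0}}k(\fq)^{\times}\otimes\Z/p^{k'}$. This is possible by Chebotarev's theorem, since an element of $F$ that is a $p^{k'}$-th power in $F(\zeta_{p^{k'}})$ is already one in $F$. Put
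\[
P=\prod_{\fq\in Q_{0}}(1-\N\fq^{-1}[\fq])\in\Lambda.
\]

(b) The series $P$ is non-zero modulo $p$. So in $(\Z/p^{k})[[T]]$ it is not a zero divisor, and it divides $T^{m-1}$ for some $m$. Fix such an $m$ and put
\[
R_{0}=(\Z/p^{k})[T]/(T^{m}),\qquad R=R_{0}[\eps]/(\eps^{\delta+1}).
\]
Then
\begin{equation}\label{eq:cancel}
g\in R_{0}\text{ and }Pg=0\quad\Longrightarrow\quad g(0)=0.
\end{equation}

(c) Choose $k''\geq k+k'$ so large that $[x]=1$ in $R_{0}$ whenever $\N x\equiv1\bmod p^{k''}$. Choose a set $Q=\{\fq_{1},\dots,\fq_{\delta}\}$ of primes outside $Q_{0}$ such that
\begin{itemize}
\item $\fq_{i}=(\pi_{i})$ with $\pi_{i}\in F_{+}$ and $\pi_{i}\equiv\exp(y_{i})\bmod p^{k''}$;
\item $e_{l}$ is a $p$-th power modulo $\fq_{i}$ if and only if $l\neq i$.
\end{itemize}
The first condition prescribes the Frobenius in an abelian extension of $F$, and it implies that $\N\fq_{i}\equiv1\bmod p^{k''}$. The second prescribes the Frobenius in $F(\zeta_{p},(\cO^{\times})^{1/p})/F(\zeta_{p})$. The group $\Gal(F(\zeta_{p})/F)$ acts on the Galois group of this Kummer extension by a non-trivial character. So the two conditions are independent, and Chebotarev's theorem applies.

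\smallskip
(d) Choose a character $\lambda:\Gal(\bar F/F)\to\Z/p^{k'}$ that is unramified outside $Q\cup Q_{0}$ and is surjective on inertia at each prime of $Q$. It exists for the following reason. The kernel of the map from $\prod_{\fq\in Q\cup Q_{0}}k(\fq)^{\times}\otimes\Z/p^{k'}$ to the corresponding ray class group modulo $p^{k'}$-th powers is the image of $\mathrm{Sel}$. By (a), any characters at $Q$ can be completed by characters at $Q_{0}$ so as to kill this image. The result extends to the ray class group, because $\Z/p^{k'}$ is self-injective. Put $\lambda_{\fq}=\lambda\circ\rec_{\fq}$ and $\lambda_{i}=\lambda_{\fq_{i}}$.

\smallskip
(e) Choose $\alpha$, $\fc$ and $\ell$ as in \S\ref{subsec:smoothing}, with $\ell$ prime to $Q\cup Q_{0}$, with $\alpha\equiv1$ modulo each prime of $Q\cup Q_{0}$, and with $\alpha\equiv1+p\bmod p^{k}$. For large $k$, the valuation of $\log\ell$ is that of $np$.

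\smallskip
Lift the restriction of $\lambda_{i}$ to $\cO^{\times}$ to a $\Z_{p}$-valued homomorphism $\tilde\lambda_{i}$, and define
\[
f:\ker\mu_{p}\longrightarrow\cok\mu_{p},\qquad f(e)=-\sum_{i}\tilde\lambda_{i}(e)\,y_{i}.
\]
By (c) and (d), the matrix of $f$ in the bases $(e_{i})$ and $(y_{i})$ lies in $\mathrm{GL}_{\delta}(\Z_{p})$.

Let $K$ be the fixed field of $\ker\lambda$. It is totally real, and totally ramified at $\fq_{1}$. Hence $\mathcal{G}=\Gal(K_{\infty}/F)$ is equal to $\Gamma\times\Z/p^{k'}$. Put $\Sigma=S\cup Q\cup Q_{0}$. Let $\zeta_{\Sigma}$ be the Deligne--Ribet pseudomeasure on $\mathcal{G}$. Its value at $\psi\kappa^{r}$ is $L_{\Sigma}(1-r,\psi)$, for $\psi$ of finite order and positive $r$ divisible by $p-1$. Write $\sigma_{\fa}\in\mathcal{G}$ for the Artin symbol of $\fa$.

The character $\chi=(1+\eps)^{\lambda}$ with values in $R^{\times}$ is well defined, since $k'=k+\delta$. Together with the projection to $\Gamma$, it gives a ring homomorphism $\Z_{p}[[\mathcal{G}]]\to R$. Let $\Theta\in R$ be the image of $(1-\sigma_{\fc})\zeta_{\Sigma}$. We compute $\Theta$ in two ways.

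\subsection{The analytic computation}

\begin{prop}\label{prop:analytic}
We have $\Theta=(-\eps)^{\delta}PM_{1}$, where $M_{1}\in R_{0}$ satisfies
\[
M_{1}(0)=\log\ell\cdot\det((\mu_{p}+f)\mu_{\infty}^{-1})\cdot j(\zeta_{F,S}^{*}(1))+O(p^{k}).
\]
\end{prop}

\begin{proof}
\emph{Step 1: $\Theta$ as the value of a cocycle.}
For $\phi\in\cS'(R)$ put
\[
\Psi(v,\phi)=\int_{D}\N x^{-1}[x]\,d\nu_{v,\phi}(x)\in R.
\]
This vanishes on boundaries, and $\Psi(\eta v,\eta\phi)=\N\eta^{-1}[\eta]\Psi(v,\phi)$ for $\eta\in F_{+}'$. Let $\Delta$ be generated by $U$ and the $\pi_{i}$. By (c), $\Psi$ is $\Delta$-invariant, so it is defined on $H_{n-1}(\Delta,\cS'(R))$.

Let $\fb$ run over representatives of the ray classes modulo $p\infty$ that are prime to $\Sigma$ and $\ell$. Let $\phi_{\fb}\in\cS'(R)$ be the characteristic function of $\fb^{-1}$, modified to have the component $\chi_{\fq}^{-1}1_{\cO_{\fq}^{\times}}$ at each $\fq\in Q\cup Q_{0}$. The integral ideals in the class of $\fb$ are the $x\fb$ with $x\in(\fb^{-1}\cap F_{+})/U$. If $x$ is prime to $\Sigma$, then $\chi(\sigma_{(x)})=\phi_{\fb}(x)$. Hence (C2) and (C3) give
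\begin{equation}\label{eq:Theta}
\Theta=\sum_{\fb}\N\fb^{-1}[\fb]\,\chi(\sigma_{\fb})\,\Psi(\vartheta\otimes\phi_{\fb}).
\end{equation}
Indeed, the corresponding identity in $\Z_{p}[[\mathcal{G}]]$ can be checked at the characters $\psi\kappa^{r}$ with $\psi$ a character of $\Gal(K/F)$.

\smallskip
\emph{Step 2: extracting $\eps^{\delta}$.} We follow the method of \cite[\S3]{DS}. For $1$-cocycles $z_{1},\dots,z_{\delta}$ of $\Delta$, put
\[
\langle z_{1},\dots,z_{\delta}\rangle=\pm(z_{1}\cup\dots\cup z_{\delta})\cap(u_{1}\wedge\dots\wedge u_{n-1}\wedge\pi_{1}\wedge\dots\wedge\pi_{\delta}).
\]
This is a homology class of degree $n-1$. We fix the sign by $\langle\ord_{\fq_{1}},\dots,\ord_{\fq_{\delta}}\rangle=u_{1}\wedge\dots\wedge u_{n-1}$.

For $\fq\in Q\cup Q_{0}$, twist the action of $\Delta$ on functions on $F_{\fq}$ by $\chi_{\fq}^{-1}$. Then the function $\chi_{\fq}^{-1}$ becomes invariant. By reciprocity, the product of these twists is trivial on $\Delta$, so the action on $\cS'(R)$ is unchanged. The part $\phi_{\fb}^{Q}$ of $\phi_{\fb}$ away from $Q$ is now $\Delta$-invariant. For $\fq\in Q$ consider the cocycle
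\[
z_{\fq}(\eta)=(1-\eta)(\chi_{\fq}^{-1}1_{\cO_{\fq}}).
\]
Its values are locally constant functions on $F_{\fq}$ that vanish near $0$. It factors through $\ord_{\fq}$, and its value at a uniformiser is $\chi_{\fq}^{-1}1_{\cO_{\fq}^{\times}}$. So the class of $\vartheta\otimes\phi_{\fb}$ is $\langle z_{\fq_{1}},\dots,z_{\fq_{\delta}}\rangle\otimes\phi_{\fb}^{Q}$.

Subtract from $z_{\fq}$ the coboundary $(1-\eta)1_{\cO_{\fq}}$. The result is divisible by $\eps$, and modulo $\eps^{2}$ it equals $-\eps\,d_{\fq}$, where
\[
d_{\fq}(\eta)=(1-\eta)(\lambda_{\fq}1_{\cO_{\fq}}).
\]
Here the action is untwisted, and $d_{\fq}(\eta)$ is extended to $0$ by its constant value $\lambda_{\fq}(\eta)$ near $0$. All these functions are $\alpha$-invariant, by (e). Since $\eps^{\delta+1}=0$, it follows that
\begin{equation}\label{eq:Theta2}
\Theta=(-\eps)^{\delta}\sum_{\fb}\N\fb^{-1}[\fb]\,\Psi\bigl(\langle d_{\fq_{1}},\dots,d_{\fq_{\delta}}\rangle\otimes\phi_{\fb}^{Q}|_{\eps=0}\bigr).
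\end{equation}

\emph{Step 3: extracting $P$.}
For any fractional ideal $\fa$ prime to $p\ell$ and to $Q$, put
\[
Z_{\fa}=\langle d_{\fq_{1}},\dots,d_{\fq_{\delta}}\rangle\otimes1_{\fa^{-1}}^{Q}\in H_{n-1}(\Delta,\cS'(\Z/p^{k})),\qquad
M_{\fa}=\N\fa^{-1}[\fa]\Psi(Z_{\fa}).
\]
Let $\eta\in F_{+}'$ be a unit at $Q$. Its action on tuples is homotopic to the identity, and it changes each $d_{\fq}$ by a coboundary. So it takes $Z_{\fa}$ to $Z_{\eta^{-1}\fa}$. Therefore $M_{\fa}$ depends only on the ray class of $\fa$ modulo $p\infty$. Now write $1_{\cO_{\fq}^{\times}}=1_{\cO_{\fq}}-1_{\fq}$ in \eqref{eq:Theta2} for each $\fq\in Q_{0}$. This gives $\Theta=(-\eps)^{\delta}PM_{1}$ with $M_{1}=\sum_{\fb}M_{\fb}$.

\smallskip
\emph{Step 4: the constant term.}
For $\fq\in Q$, the Haar integral of $d_{\fq}(\eta)$ is $\lambda_{\fq}(\eta)$ modulo $p^{k}$. This is clear when $\eta$ is a unit at $\fq$. For a uniformiser it follows from $\N\fq\equiv1\bmod p^{k}$ and $\sum_{x\in k(\fq)^{\times}}\lambda_{\fq}(x)=0$. Hence $I(Z_{\fa})=\N\fa\cdot\langle\lambda_{1},\dots,\lambda_{\delta}\rangle$. Proposition \ref{prop:residue} now gives
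\[
M_{1}(0)=\frac{h_{+}}{p^{n}}\det\begin{pmatrix}\log\alpha&0\\ (\log u_{l})_{l}&(\lambda_{i}(u_{l}))_{l,i}\\ (\log\pi_{l})_{l}&(\lambda_{i}(\pi_{l}))_{l,i}\end{pmatrix}+O(p^{k}),
\]
where the values of the $\lambda_{i}$ are lifted to $\Z_{p}$. We may replace $\log\pi_{l}$ by $y_{l}$. The upper left $n\times n$ block has kernel of dimension $\delta$, because $\Tr\log\alpha=\log\ell\neq0$. By Lemma \ref{lem:perturb}, the determinant is that of $\log\alpha$ and the $n-1$ vectors $\log u_{l}-\sum_{i}\tilde\lambda_{i}(u_{l})y_{i}$. These vectors have trace zero, so we may replace $\log\alpha$ by the scalar $(\log\ell)/n$. Comparison with \eqref{eq:acnf} completes the proof.
\end{proof}

\subsection{The algebraic computation}
We use the following form of the abelian equivariant main conjecture \cite[Theorem 1.1]{JN2}. Let $C^{\bullet}$ be the Pontryagin dual of $R\Gamma_{\textup{\'et}}(\cO_{K_{\infty},\Sigma},\Q_{p}/\Z_{p})$. Then the image of $\zeta_{\Sigma}$ in the relative $K_{0}$-group of $\Z_{p}[[\mathcal{G}]]$ and its total ring of fractions is $-[C^{\bullet}]$. This needs no hypothesis on $\mu$-invariants.

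\begin{prop}\label{prop:algebraic}
The function $\zeta_{F,p}$ has order $\dim V-1$ at $s=1$. We have $\Theta=(-\eps)^{\delta}PM_{2}$, where $M_{2}\in R_{0}$ satisfies
\[
M_{2}(0)=\log\ell\cdot\det(\nabla+f')\cdot\zeta_{F,p}^{*}(1)+O(p^{k}).
\]
\end{prop}

\begin{proof}
\emph{Step 1: a presentation.}
Let $G_{\Sigma}$ and $G_{S}$ be the Galois groups of the maximal pro-$p$-extensions of $F$ unramified outside $\Sigma$ and $S$. The group $G_{\Sigma}$ has cohomological dimension at most $2$ and Euler characteristic $0$, and its cohomology is the \'etale cohomology of $\cO_{F,\Sigma}$ \cite[(8.3.18), (8.7.4), (10.4.8)]{NSW}.

For $\fq\in Q\cup Q_{0}$, the local pro-$p$ Galois group has generators $\sigma_{\fq},\tau_{\fq}$ and the single relation
\[
r_{\fq}=\sigma_{\fq}\tau_{\fq}\sigma_{\fq}^{-1}\tau_{\fq}^{-\N\fq}.
\]
We arrange that $\lambda(\tau_{\fq})=1$ for $\fq\in Q$. Complete the $\tau_{\fq}$ to a generating set of $G_{\Sigma}$ by elements $x_{0},\dots,x_{g}$. We take $x_{0}$ to have image $(\gamma,0)$ in $\mathcal{G}$, and the other $x_{i}$ to have trivial image in $\Gamma$. Let $\mathfrak{F}$ be the free pro-$p$-group on all these generators, let $\mathfrak{R}$ be the kernel of $\mathfrak{F}\to G_{\Sigma}$, and lift the $\sigma_{\fq}$ to $\mathfrak{F}$.

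The space $\mathfrak{R}/\mathfrak{R}^{p}[\mathfrak{R},\mathfrak{F}]$ contains $H_{2}(G_{\Sigma},\F_{p})$. It has dimension $g+|Q\cup Q_{0}|$, because the Euler characteristic vanishes. The class of $r_{\fq}$ in it is the image of a generator of $H_{2}(F_{\fq},\F_{p})$. Since $\zeta_{p}\notin F$, Poitou--Tate duality shows that $H^{2}(G_{\Sigma},\F_{p})\to\bigoplus_{\fq}H^{2}(F_{\fq},\F_{p})$ is surjective. So the classes of the $r_{\fq}$ are independent. Complete them to a basis by relations $r_{1},\dots,r_{g}$.

The Fox derivatives of these relations give a free resolution of $\Z_{p}$ over $\Z_{p}[[G_{\Sigma}]]$ of length two \cite[(5.6.6), (5.6.7)]{NSW}. Its base change to $\Z_{p}[[\mathcal{G}]]$ represents $C^{\bullet}$. Let $J$ be the square matrix obtained from the Fox matrix over $\Z_{p}[[\mathcal{G}]]$ by deleting the column of $x_{0}$. The main conjecture says that
\begin{equation}\label{eq:MC}
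(x_{0}-1)\zeta_{\Sigma}=u\det J\quad\text{for some }u\in\Z_{p}[[\mathcal{G}]]^{\times}.
\end{equation}
Writing $\mathrm{d}$ for the vector of Fox derivatives, the row of $r_{\fq}$ is
\begin{equation}\label{eq:fox}
(1-\tau_{\fq})\,\mathrm{d}\sigma_{\fq}+\Bigl(\sigma_{\fq}-\sum_{i=0}^{\N\fq-1}\tau_{\fq}^{i}\Bigr)\mathrm{d}\tau_{\fq}.
\end{equation}

\emph{Step 2: projection to $\Lambda$.}
Over $\Lambda$, the row \eqref{eq:fox} becomes $([\fq]-\N\fq)\,\mathrm{d}\tau_{\fq}$. Define matrices over $\Lambda$ by
\[
A=(\partial r_{l}/\partial x_{i})_{1\leq l,i\leq g},\qquad
B=(\partial r_{l}/\partial\tau_{\fq})_{1\leq l\leq g,\ \fq\in Q},\qquad
C=(\partial\sigma_{\fq}/\partial x_{i})_{\fq\in Q,\ 1\leq i\leq g}.
\]
The image of $J$ over $\Lambda$ presents the $\Sigma$-ramified Iwasawa module of $F_{\infty}$. Killing the $\tau_{\fq}$ shows that $A$ presents $X$. Let $\zeta_{S}(T)$ be the series with $\zeta_{F,p}(s)=\zeta_{S}(\kappa(\gamma)^{1-s}-1)$. The image of $\zeta_{\Sigma}$ is $\zeta_{S}\prod_{\fq\in Q\cup Q_{0}}(1-\N\fq^{-1}[\fq])$. If $\bar u\in\Lambda^{\times}$ is the image of $u$, then \eqref{eq:MC} gives
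\begin{equation}\label{eq:MC0}
T\zeta_{S}=u_{0}\det A,\qquad u_{0}=\bar u\prod_{\fq\in Q\cup Q_{0}}(-\N\fq).
\end{equation}
So $T\zeta_{S}=cT^{d}+\cdots$ with $c\neq0$ and $d=\dim V$. This gives the order of $\zeta_{F,p}$, and
\begin{equation}\label{eq:lead}
\zeta_{F,p}^{*}(1)=c\,(-\varrho)^{d-1}.
\end{equation}

\emph{Step 3: projection to $R$.}
Let $\fq\in Q$. In $R$ we have $[\fq]=1$, and the sum in \eqref{eq:fox} equals $1$ because $\N\fq\equiv1\bmod p^{k+k'}$. So this row is divisible by $\eps$, and modulo $\eps^{2}$ it equals $\eps(-\mathrm{d}\sigma_{\fq}+\lambda(\sigma_{\fq})\,\mathrm{d}\tau_{\fq})$. We extract $\eps$ from these $\delta$ rows. We may then put $\eps=0$ in what remains and expand along the rows indexed by $Q_{0}$. Note that $\lambda(\sigma_{\fc})=0$ by (e). Thus \eqref{eq:MC} gives $\Theta=(-\eps)^{\delta}PM_{2}$, where
\[
M_{2}=\frac{1-[\fc]}{T}\cdot u_{0}\cdot\det\begin{pmatrix}A&B\\-C&W\end{pmatrix}
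\]
for some $\delta\times\delta$ matrix $W$. The kernel of $A(0)$ has rank $\delta$. So by Lemma \ref{lem:perturb},
\begin{equation}\label{eq:M2}
M_{2}(0)\equiv-\frac{\log\ell}{\varrho}\,u_{0}(0)\det\bigl(A(0)+B(0)C(0)\bigr)\bmod p^{k}.
\end{equation}

\emph{Step 4: the perturbation.}
Every $x\in X^{\Gamma}$ has the form $aA(T)/T$ for a unique $a\in\Z_{p}^{g}$ with $aA(0)=0$. Let $f_{1}(x)\in X_{\Gamma}$ be the class of $aB(0)C(0)$.

The vector $aA(T)/T$ also defines a lift $\tilde x$ of $x$ to the $\Sigma$-ramified Iwasawa module. The relations $r_{l}$ show that $T\tilde x$ lies in the inertia submodule, and that its component at $\fq\in Q$ is $-(aB)_{\fq}\tau_{\fq}$. By \eqref{eq:theta},
\[
(aB(0))_{\fq_{i}}\equiv-\lambda_{i}(\theta_{\gamma}x)\bmod p^{k}.
\]
The exponent of $x_{0}$ in $\sigma_{\fq_{i}}$ is divisible by $p^{k}$, up to a bounded factor. So the $i$-th row of $C(0)$ represents $\sigma_{\fq_{i}}+O(p^{k})$ in the fixed finitely generated module $G_{S}^{\mathrm{ab}}$. There $\sigma_{\fq_{i}}=\rec_{p}(\pi_{i})^{-1}$, and so this row represents $-\rec(y_{i})+O(p^{k})$ in $\cok\nabla$. Combining these two facts gives
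\[
f_{1}=-\rec\circ f\circ\theta_{\gamma}+O(p^{k})=-\varrho f'+O(p^{k})
\]
in the fixed space $\mathrm{Hom}(\ker\nabla,\cok\nabla)$.

The operator $T_{V}$ is the product of $\varrho\nabla$ and a unipotent automorphism that is the identity on $\ker\nabla$. So Lemma \ref{lem:presentation} and \eqref{eq:MC0} give
\[
u_{0}(0)\det\bigl(A(0)+B(0)C(0)\bigr)=c\det(-T_{V}+f_{1})=c\,(-\varrho)^{d}\det(\nabla+f')+O(p^{k}).
\]
Now substitute this into \eqref{eq:M2} and use \eqref{eq:lead}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cnf}]
Propositions \ref{prop:analytic} and \ref{prop:algebraic} show that $P(M_{1}-M_{2})=0$ in $R_{0}$. By \eqref{eq:cancel}, $M_{1}(0)=M_{2}(0)$ in $\Z/p^{k}$. Hence
\[
\log\ell\cdot\det(\nabla+f')\cdot\bigl(\zeta_{F,p}^{*}(1)-\Omega_{j}^{*}(\one)\,j(\zeta_{F,S}^{*}(1))\bigr)=O(p^{k}).
\]
For large $k$, the first two factors are non-zero and their valuations do not depend on $k$. This follows from (e), from Lemma \ref{lem:perturb}, and from the fact that the matrix of $f$ lies in $\mathrm{GL}_{\delta}(\Z_{p})$. The third factor does not depend on $k$ at all. Letting $k\to\infty$ shows that it is zero.
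\end{proof}

\section{Rational-valued characters}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $E/F$ be a finite Galois extension of totally real number fields with group $G$, and let $p$ be an odd prime. Let $\rho$ be a rational-valued virtual character of $G$. There is a root of unity $\xi(\rho)\in\Z_{p}^{\times}$, independent of $j$ and $\Sigma$, such that
\[
L_{p,\Sigma}^{*}(1,\rho)=\xi(\rho)\cdot\Omega_{j}^{*}(\rho)\cdot j\bigl(L_{\Sigma}^{*}(1,\rho)\bigr).
\]
It has the following properties.
\begin{enumerate}
\item The order of $\xi(\rho)$ divides $\gcd(n_{\rho},p-1)$. In particular, $\xi(\rho)=1$ if $\rho\in\Perm(G)$.
\item Suppose that $\rho=\Tr_{K/\Q}\circ\chi$, where $K\subseteq\Q(\zeta_{p})$ has degree $e$ and $\chi$ is a $K$-valued virtual character. Then the order of $\xi(\rho)$ divides $\gcd(n_{\rho},(p-1)/e)$.
\end{enumerate}
\end{theorem}

By Remark \ref{rmk:sigma} we may assume that $\Sigma$ contains the places ramified in $E/F$. Fix a $\Q[G]$-isomorphism $g:E^{0}\to\Q\otimes\cO_{E}^{\times}$ and a $G$-isomorphism $f:\ker\mu_{p}\to\cok\mu_{p}$. For complex and $p$-adic virtual characters $\chi$, respectively, put
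\[
A_{\infty}(\chi)=\frac{L_{\Sigma}^{*}(1,\chi)}{\det(\mu_{\infty}g)^{\chi}},\qquad
A_{p}(\chi)=\frac{L_{p,\Sigma}^{*}(1,\chi)\det(\nabla+f')^{\chi}}{\det((\mu_{p}+f)g)^{\chi}}.
\]
Both are multiplicative in $\chi$. The first commutes with complex conjugation. The second commutes with $\Gal(\bar\Q_{p}/\Q_{p})$, by the interpolation property and because the maps involved are defined over $\Q_{p}$. Stark's conjecture at $s=1$ is known for rational-valued $\rho$, and says that $A_{\infty}(\rho)\in\Q^{\times}$; see \cite[Chapitre II]{Ta} and \cite[Remark 3.4]{JN}. We also need the following known consequence of the class number formula.

\begin{lemma}\label{lem:valuation}
For each prime $\ell$ there is a $\Gal(\bar\Q_{\ell}/\Q_{\ell})$-equivariant homomorphism $a_{\ell}$ from the $\bar\Q_{\ell}$-valued virtual characters of $G$ to $\bar\Q_{\ell}^{\times}$ such that $A_{\infty}(\rho)/a_{\ell}(\rho)\in\Z_{\ell}^{\times}$ for all rational-valued $\rho$.
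\end{lemma}

\begin{proof}
The element $T\Omega(E/F,1)\in K_{0}(\Z[G],\R)$ of Breuning and Burns \cite[\S3]{BB} compares the equivariant leading term at $s=1$ with an Euler characteristic formed using $\mu_{\infty}$. Using $g^{-1}$ in place of $\mu_{\infty}$ gives an Euler characteristic in $K_{0}(\Z[G],\Q)$. Its component at $\ell$ is the boundary of an element of $K_{1}(\Q_{\ell}[G])$. The determinants of this element, inverted if the sign convention requires it, define $a_{\ell}$. The valuation of $A_{\infty}(\rho)/a_{\ell}(\rho)$ is then the valuation of the $\rho$-component of $T\Omega(E/F,1)$.

For $\rho=\ind_{H}^{G}\one_{H}$ this vanishes, by functoriality and the class number formula for $E^{H}$; see \cite[Theorem 9.1(ii)]{JN}, applied to $E^{H}/E^{H}$. It is additive in $\rho$, so by Artin induction it vanishes for all rational-valued $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
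The displayed formula holds with $\xi(\rho)=A_{p}(\rho)/A_{\infty}(\rho)$. This lies in $\Q_{p}^{\times}$ and is independent of $j$. Both $L$-functions are invariant under induction. So Theorem \ref{thm:cnf} for $E^{H}$ and Lemma \ref{lem:omega}(2) give $\xi(\ind_{H}^{G}\one_{H})=1$. Hence $\xi(\rho)^{n_{\rho}}=1$. The roots of unity in $\Q_{p}$ have order dividing $p-1$, and this proves (1).

For (2), we first show that $A_{\infty}(\rho)$ is a local norm from $K$ at every place other than $p$. At a prime $\ell\neq p$, the number $a_{\ell}(\rho)$ is a local norm by equivariance. Units are also local norms, because $\ell$ is unramified in $K$. So Lemma \ref{lem:valuation} applies. At the infinite place there is nothing to prove if $K$ is real. If $K$ is imaginary, then $A_{\infty}(\rho)$ is a product of pairs of complex conjugate numbers, so it is positive.

By the reciprocity law for $K/\Q$, the number $A_{\infty}(\rho)$ is a local norm at $p$ as well. The same is true of $A_{p}(\rho)$, by equivariance. Thus $\xi(\rho)$ is a norm from a totally ramified extension of $\Q_{p}$ of degree $e$. It is therefore an $e$-th power modulo $p$, and so $\xi(\rho)^{(p-1)/e}=1$.
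\end{proof}

\subsection{The relation to the original conjecture}

\begin{corollary}\label{cor:original}
Let $\rho$ be a rational-valued character of $G$. Then
\[
\lim_{s\to1}(s-1)^{\langle\rho,\one_{G}\rangle}L_{p,\Sigma}(s,\rho)=\xi(\rho)\cdot\Omega_{j}(\rho)\cdot j\bigl(L_{\Sigma}^{*}(1,\rho)\bigr).
\]
If $\xi(\rho)=1$, then \eqref{eq:stark} holds for $\rho$ if and only if $\Omega_{j}(\rho)\neq0$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:cnf}, Lemma \ref{lem:omega}(2) and Artin induction, $L_{p,\Sigma}(s,\rho)$ has order $\dim V^{\rho}-\langle\rho,\one_{G}\rangle$ at $s=1$. Now use Lemma \ref{lem:omega}(1). If $\Omega_{j}(\rho)=0$, both sides vanish. Otherwise the formula is that of Theorem \ref{thm:main}. The last claim follows because leading terms are non-zero.
\end{proof}

\begin{remark}
For an arbitrary character $\rho$, equality \eqref{eq:starkstar} says that $A_{p}(\rho)=j(A_{\infty}(\rho^{j^{-1}}))$. If this holds for all $j$, then Stark's conjecture at $s=1$ holds for $\rho^{j^{-1}}$. So \cite[Corollary 4.18]{JN} remains true with the weaker hypothesis \eqref{eq:starkstar} in place of \eqref{eq:stark}. In particular, any extension of Theorem \ref{thm:main} to all characters would prove Stark's conjecture for all totally real extensions.
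\end{remark}

\section{New cases of the conjecture}

\subsection{Symmetric and affine groups}

\begin{corollary}
Suppose that one of the following holds.
\begin{enumerate}
\item Every character of $G$ lies in $\Perm(G)$; for example, $G\cong S_{n}$.
\item $G\cong\F_{q}\rtimes\F_{q}^{\times}$ and the fixed field of the commutator subgroup is abelian over $\Q$.
\end{enumerate}
Then \eqref{eq:starkstar} holds for every character $\rho$ of $G$ and every odd prime $p$. Moreover, \eqref{eq:stark} holds for $\rho$ if and only if $\Omega_{j}(\rho)\neq0$.
\end{corollary}

\begin{proof}
In case (1) apply Theorem \ref{thm:main}. In case (2), the only possible non-linear irreducible character is $\ind_{\F_{q}^{\times}}^{G}\one-\one_{G}$, which lies in $\Perm(G)$. The linear characters satisfy \eqref{eq:stark} by \cite[Theorem 6.2]{JN}, and hence \eqref{eq:starkstar} by Lemma \ref{lem:omega}(1). The last claim also follows from Lemma \ref{lem:omega}(1).
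\end{proof}

\subsection{Characters outside the permutation ring}

\begin{corollary}
Equality \eqref{eq:starkstar} holds for every rational-valued character of $G$ if $|G|$ is prime to $p-1$. For arbitrary $G$, it holds for $\Tr_{\Q(\zeta_{p})/\Q}\circ\chi$ whenever $\chi$ is a character with values in $\Q(\zeta_{p})$.
\end{corollary}

\begin{proof}
Apply parts (1) and (2) of Theorem \ref{thm:main}, respectively.
\end{proof}

The first statement covers all groups of odd order when $p$ is a Fermat prime. For $p=3$, the second covers the faithful four-dimensional rational character of $Q_{8}\times C_{3}$. This is Serre's example of a rational representation that is not a virtual permutation representation \cite[Exercise 13.4]{Se1}.

\subsection{An unconditional non-abelian family}

\begin{theorem}
Let $p$ be an odd prime and let $2^{a}$ exactly divide $p-1$. Let $G=C_{p}\rtimes C_{2^{a+1}}$, where a generator of $C_{2^{a+1}}$ acts by inversion. Let $\rho$ be induced from the non-trivial character of the subgroup $Z$ of order two. Then \eqref{eq:stark} holds for $\rho$ and for every totally real Galois extension $E/\Q$ with group $G$.
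\end{theorem}

\begin{proof}
We have $\rho=\ind_{1}^{G}\one-\ind_{Z}^{G}\one\in\Perm(G)$. By Corollary \ref{cor:original}, it suffices to show that $\Omega_{j}(\chi)\neq0$ for each irreducible constituent $\chi$ of $\rho$. We use the argument of Ax and Brumer.

First, the simple component of $\Q_{p}[G]$ belonging to $\chi$ is a division algebra. This is clear if $\chi$ is linear. Otherwise it is the cyclic algebra attached to the ramified quadratic extension $\Q_{p}(\zeta_{p})/\Q_{p}(\zeta_{p}+\zeta_{p}^{-1})$ and a primitive $2^{a}$-th root of unity in $\Q_{p}$. This root of unity is not a square modulo $p$, so it is not a norm.

The corresponding component of $\Q_{p}\otimes\cO_{E}^{\times}$ is free of rank one over this division algebra. So $\mu_{p}$ is either injective or zero on it. Let $\eta$ be a Minkowski unit of $E$, and embed $E$ in $\C_{p}$. If $\mu_{p}$ were zero on this component, then $\sum_{\sigma\in G}\chi(\sigma^{-1})\log(\sigma\eta)=0$. By Brumer's theorem \cite{Br}, the only linear relations with algebraic coefficients among the $\log(\sigma\eta)$ are those whose coefficients are all equal. As $\chi$ is not constant, this is a contradiction.
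\end{proof}

\begin{remark}
For $p\equiv3\bmod4$, the group $G$ is dicyclic of order $4p$. In all cases $E$ contains a totally real dihedral field of degree $2p$, for which Leopoldt's conjecture at $p$ is not known in general. So the theorem does not follow from \cite[Proposition 5.3]{JN}.
\end{remark}

\end{document}
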